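\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mM}{\mathcal{M}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Crit}{Crit}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title{Pair correlation for quadratic sequences over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a Laurent series $\alpha$ over $\FF_q$, one can ask whether the fractional parts of $\alpha x^2$, for $x$ monic of large degree, are spaced like independent random points. Over the integers, Rudnick and Sarnak conjectured that the pair correlation is Poissonian for every Diophantine $\alpha$. We prove the analogue of their conjecture over $\FF_q[t]$ for every fixed odd $q>2^{48}$, with a power saving. For larger $q$ the theorem covers every Diophantine type below $3$, and this threshold is sharp. It also applies to $\alpha x^2+\beta x$, and it detects Poissonian behavior at scales far below the mean spacing.
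\end{abstract}

\maketitle

\section{Introduction}

Once a sequence is known to be equidistributed modulo $1$, the next question is how its first $N$ terms are arranged at the scale $1/N$ of their mean spacing. The basic statistic at this scale is the pair correlation. A real sequence $(\theta_i)$ has \textit{Poissonian pair correlation} if, for every $s>0$,
\[
\frac1N\,\#\bigl\{1\le i\ne j\le N:\ \|\theta_i-\theta_j\|\le s/N\bigr\}\longrightarrow 2s,
\]
as happens for independent uniform points. Rudnick--Sarnak \cite{RS} proved this for $\theta_i=\alpha i^2$ and \textit{almost every} $\alpha$, and Marklof--Str\"ombergsson \cite{MS} and Heath-Brown \cite{HB} found other proofs.

Individual values of $\alpha$ are much harder. Rudnick--Sarnak conjectured that the same conclusion holds for every \textit{Diophantine} $\alpha$, meaning that $\|a\alpha\|\gg_\epsilon a^{-1-\epsilon}$ for all $\epsilon>0$; see also Rudnick--Sarnak--Zaharescu \cite{RSZ}. To our knowledge this is open even for $\alpha=\sqrt2$. Heath-Brown \cite{HB} obtained an approximate version for large $s$, and he and Truelsen \cite{Tr} related the problem to the distribution of products in arithmetic progressions. For quadratic polynomials with a linear term, Marklof--Yesha \cite{MY} gave Diophantine conditions under which an \textit{averaged} pair correlation converges.

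In this paper we solve the problem over $\FF_q[t]$, with $q$ odd, large and \textit{fixed}. Let $K=\FF_q((1/t))$, with absolute value $|\theta|=q^{\deg\theta}$. Let $\TT=\{\theta:|\theta|<1\}$, and normalize Haar measure by $\vol(\TT)=1$. Each $\theta\in K$ is the sum of a polynomial and a fractional part $\{\theta\}\in\TT$, and we put $\|\theta\|=|\{\theta\}|$. Let $\mM_n$ be the set of the $q^n$ monic polynomials of degree $n$. Fix
\[
f(x)=\alpha x^2+\beta x,\qquad \alpha,\beta\in K.
\]
For a compact open set $I\subset K$, define
\[
N_n(I)=\#\bigl\{(x,y)\in\mM_n^2:\ x\ne y,\ \{f(x)-f(y)\}\in I\bigr\},
\qquad R_n(I)=q^{-n}N_n(t^{-n}I).
\]
The pair correlation of $f$ is \defi{Poissonian} if $R_n(I)\to\vol(I)$ for every such $I$.

For $\kappa\ge2$, we say that $\alpha$ has \defi{type $\kappa$} if $\|a\alpha\|\gg|a|^{1-\kappa}$ for all nonzero $a\in\FF_q[t]$. It is \defi{Diophantine} if it has type $\kappa$ for every $\kappa>2$. More generally, the pair $(\alpha,\beta)$ has \defi{type $\kappa$} if there is a $c_0>0$ with
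\begin{equation}\label{eq:type}
\|a\alpha+b\beta\|\ge c_0\bigl(|a|\max(1,|b|)\bigr)^{1-\kappa}
\quad\text{for all $a,b\in\FF_q[t]$ with $\deg a>\deg b$.}
\end{equation}
Thus $(\alpha,0)$ has type $\kappa$ exactly when $\alpha$ does.

\begin{thm}\label{thm:main}
Let $q$ be an odd prime power and let $f(x)=\alpha x^2+\beta x$.
\begin{enumerate}
\item Suppose that $(\alpha,\beta)$ has type $\kappa<3$ and that $q>2^{24\kappa/(3-\kappa)}$. Then there is a $\delta=\delta(q,\kappa)>0$ such that
\[
R_n(I)=\vol(I)+O(q^{-\delta n})
\]
for every compact open $I\subset K$. In particular, if $q>2^{48}$, then $\alpha x^2$ has Poissonian pair correlation for every Diophantine $\alpha$.

\item Suppose that $\beta=0$, that $\alpha$ has type $\kappa$, and that $q>2^{32\kappa/\epsilon}$, where $0<\epsilon<1$. Then there is a $\delta=\delta(q,\kappa,\epsilon)>0$ such that
\[
N_n(B)=q^{2n}\vol(B)\bigl(1+O(q^{-\delta n})\bigr)
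\]
uniformly over all balls $B\subsetneq\TT$ with $\vol(B)\ge q^{-(2-\epsilon)n/(\kappa-1)}$.

\item Suppose that $\beta=0$ and that $\alpha$ does not have type $3$. Then $\limsup_n R_n(\TT)=\infty$.
\end{enumerate}
\end{thm}

\begin{rmk}
Suppose that $\alpha$ has type $\kappa$. Clearing denominators shows that $(\alpha,\beta)$ has type $\kappa$ for every $\beta\in\FF_q(t)$. If $\kappa>2$, the Borel--Cantelli lemma gives the same for almost every $\beta$. We assume that $q$ is odd because $f$ is additive in characteristic $2$.

The theorem does not decide the cases of small $q$ or of type exactly $3$. It makes no claim about correlations of three or more points, or about the conjecture over the integers.
\end{rmk}

Here is what the theorem says for a quadratic irrational.

\begin{example}
Let $\alpha=\sqrt{t^2+1}\in K$. If $a\neq0$ and $a'$ is the polynomial part of $a\alpha$, then
\[
\|a\alpha\|\cdot|a\alpha+a'|=|a^2(t^2+1)-a'^2|\ge1 .
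\]
So $\|a\alpha\|\ge(q|a|)^{-1}$, and $\alpha$ has type $2$. For odd $q>2^{48}$, the sequence $\{x^2\sqrt{t^2+1}\}$ therefore has Poissonian pair correlation.

Write $N=q^n$, and cut $\TT$ into $N$ balls of equal volume. The squares of the numbers of $x\in\mM_n$ landing in these balls sum to $N+NR_n(\TT)=(2+o(1))N$. By Cauchy--Schwarz, at least $(\frac12-o(1))N$ of the balls are occupied. If $q>2^{64/\epsilon}$, then part (2) and the inequality above locate the smallest gap:
\[
N^{-2}\ll\min_{x\ne y\in\mM_n}\|\alpha x^2-\alpha y^2\|\ll N^{-2+\epsilon}.
\]
\end{example}

\subsection{Method of proof and outline}
Put $u=x-y$ and $v=x+y$, so that $f(x)-f(y)=u(\alpha v+\beta)$. Prescribing the first $m$ digits of this series gives $m$ bilinear equations in about $2n$ unknowns. At the scale of the mean spacing we have $m\approx n$, and square-root cancellation in each Gauss sum only gives an error term as large as the main term. We instead count points on the variety defined by the equations. Its critical points are governed by the multiplication map of the pencil spanned by $u$ and $v$. The Diophantine condition makes the critical locus small, of codimension linear in $n$, and this determines a linear range of the top cohomology.

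Counting points on a complete intersection by bounding its singular locus goes back to Hooley and Katz \cite{Ho}. The closest earlier work is that of Sawin \cite{Sa1}, who combined this principle with Katz's bound on Betti numbers to estimate divisor sums in short intervals for fixed large $q$. We follow that strategy. When $\beta=0$, the reduction in \cite{HB,Tr} also suggests a second route, through Sawin's theorem on squarefree progressions \cite{Sa2}. We do not use progressions. We bound the critical locus directly in terms of the approximation properties of $\alpha$ and $\beta$, which treats the linear term and all balls together.

In Section~\ref{sec:forms} we collect two classical facts on binary forms and restate the Diophantine conditions as linear algebra. In Section~\ref{sec:smooth} we bound the critical locus, first at infinity (Proposition~\ref{prop:infinity}) and then everywhere (Proposition~\ref{prop:critical}). Section~\ref{sec:count} turns such a bound into a point count. In Section~\ref{sec:pairs} we prove an estimate at a single scale (Theorem~\ref{thm:scale}) and deduce Theorem~\ref{thm:main}.

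\subsection{Conventions}
Let $k$ be an algebraic closure of $\FF_q$. Dimensions and cohomology are taken over $k$, the latter with coefficients in $\QQ_\ell$ for a prime $\ell\nmid q$. We extend $|\cdot|$ and $\|\cdot\|$ to $k((1/t))$ by the same formulas, and we put $\deg0=-\infty$. A ball of volume $q^{-m}$ is a coset of $t^{-m}\TT$. The implied constants in Theorem~\ref{thm:main} may depend on $q$, $f$, $\kappa$, $\epsilon$ and $I$.

\section{Binary forms}\label{sec:forms}

\subsection{Multiplication maps}
Let $S_d\subset k[t]$ be the space of polynomials of degree at most $d$. We identify it with $H^0(\PP^1,\mO(d))$. A nonzero element of $S_d$ then has a divisor of degree exactly $d$, which may contain $\infty$. The first lemma is the base point free pencil trick.

\begin{lem}\label{lem:pencil}
Let $L\subset S_d$ be a nonzero subspace whose base divisor has degree $h$ and equation $z\in S_h$. If $d'\ge d$, then the products $L\cdot S_{d'}$ span $zS_{d+d'-h}$.
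\end{lem}

\begin{proof}
After dividing by $z$ we may assume $h=0$. The case $d=0$ is clear. Otherwise $L$ contains two sections without a common zero, and they give an exact sequence
\[
0\to\mO(d'-d)\to\mO(d')^{\oplus2}\to\mO(d+d')\to0 .
\]
The claim follows because $H^1(\PP^1,\mO(d'-d))=0$.
\end{proof}

The second lemma is Sylvester's description of Hankel matrices of small rank.

\begin{lem}\label{lem:hankel}
Let $\varphi$ be a linear form on $S_{r+s-2}$. Suppose that the pairing $(u,\lambda)\mapsto\varphi(u\lambda)$ on $S_{r-1}\times S_{s-1}$ has rank $\rho<\min(r,s)$. Then there are $h\le\rho$ and a nonzero $z\in S_h$ with $\varphi(zS_{r+s-2-h})=0$.
\end{lem}

\begin{proof}
By symmetry we may assume $r\le s$. The left kernel $L\subset S_{r-1}$ has dimension $r-\rho>0$. Let $z\in S_h$ define its base divisor. Since $L\subset zS_{r-1-h}$, we have $h\le\rho$. The form $\varphi$ vanishes on $L\cdot S_{s-1}$, which spans $zS_{r+s-2-h}$ by Lemma~\ref{lem:pencil}.
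\end{proof}

\subsection{Diophantine conditions}
Write $\Res\theta$ for the coefficient of $t^{-1}$ in $\theta\in k((1/t))$. Then
\begin{equation}\label{eq:duality}
\Res(\theta w)=0\text{ for all }w\in S_{d-1}\quad\Longleftrightarrow\quad\|\theta\|<q^{-d}.
\end{equation}
In the next definition, $n$ will be the degree of $x$, $q^{-m}$ the volume of the ball, and $j$ a lower bound for the codimension of the critical locus.

\begin{dfn}\label{dfn:admissible}
A triple of integers $(n,m,j)$ with $m\ge1$ and $2\le j<n$ is \defi{admissible} if the following hold for $a,b\in\FF_q[t]$.
\begin{enumerate}
\item[(A1)] If $a\ne0$ and $\deg a<m+2j$, then $\|a\alpha\|\ge q^{-(2n-2j-1)}$.
\item[(A2)] If $n\le\deg a<m+j$ and $\deg b<m+j-n$, then $\|a\alpha+b\beta\|\ge q^{-(2n-j)}$.
\end{enumerate}
\end{dfn}

When $\beta=0$, condition (A2) follows from (A1).

\begin{lem}\label{lem:extension}
If $(n,m,j)$ is admissible, then \textup{(A1)} and \textup{(A2)} hold for all $a,b\in k[t]$, and
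\begin{equation}\label{eq:size}
m+4j\le2n-1.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:duality}, condition (A1) says that the linear map
\[
S_{m+2j-1}\to S_{2n-2j-2}^\vee,\qquad a\mapsto\bigl(w\mapsto\Res(a\alpha w)\bigr),
\]
is injective on $\FF_q$-points. This map is defined over $\FF_q$, so it is injective over $k$. Comparing dimensions gives \eqref{eq:size}.

Likewise, the pairs $(a,b)$ with $\deg a<m+j$, $\deg b<m+j-n$ and $\|a\alpha+b\beta\|<q^{-(2n-j)}$ form a $k$-vector space defined over $\FF_q$. By (A2), its $\FF_q$-points lie in the subspace $\deg a<n$. They span the space, so all of its points do.
\end{proof}

\section{Smoothness}\label{sec:smooth}

Suppose that $Z\subset\PP^r\times\PP^s$ is defined by $c$ given forms of bidegree $(1,1)$. Its \defi{critical locus} $\Crit(Z)$ is the closed set of points of $Z$ at which the differentials of these forms are linearly dependent. Away from $\Crit(Z)$, the scheme $Z$ is smooth of dimension $r+s-c$.

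For the rest of this section, fix an admissible triple $(n,m,j)$ and a subspace $\Lambda\subset S_{m-1}$, defined over $\FF_q$, of dimension $c\in\{m-1,m\}$. Put
\[
e=2n-2-c,\qquad \theta_0=2\alpha t^n+\beta .
\]
Let $Y_\Lambda\subset\PP(S_{n-1})\times\PP(S_{n-1}\oplus k)$ be the scheme of points $([u],[v:\eta])$ satisfying
\begin{equation}\label{eq:Y}
\Res\bigl(\lambda u(\alpha v+\eta\theta_0)\bigr)=0\qquad\text{for all }\lambda\in\Lambda.
\end{equation}
Let $X_\Lambda\subset\PP(S_{n-1})\times\PP(S_{n-1})$ be its section by $\eta=0$. Each is defined by $c$ forms, indexed by a basis of $\Lambda$. The expected dimensions of $X_\Lambda$ and $Y_\Lambda$ are $e$ and $e+1$.

\subsection{The section at infinity}
The equations of $X_\Lambda$ depend only on the product $uv$. We will see that at a critical point this product has a large square factor.

\begin{prop}\label{prop:infinity}
We have $\dim\Crit(X_\Lambda)\le e-j$.
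\end{prop}

\begin{proof}
For $\lambda\in\Lambda$, let $\varphi_\lambda$ be the linear form $w\mapsto\Res(\alpha\lambda w)$ on $S_{2n-2}$. Let $W$ be the common kernel of these forms, so that $X_\Lambda$ is the locus where $uv\in W$.

\textbf{Step 1}: Let $z\in S_{2j}$ and $\lambda\in\Lambda$ be nonzero. Then $\lambda z$ is nonzero of degree less than $m+2j$. By (A1) over $k$ and \eqref{eq:duality},
\begin{equation}\label{eq:separate}
\varphi_\lambda\text{ does not vanish on }zS_{2n-2-2j}.
\end{equation}
The $c$ equations of $W$ therefore remain independent on $zS_{2n-2-2j}$, and
\begin{equation}\label{eq:slice}
\dim\PP\bigl(W\cap zS_{2n-2-2j}\bigr)=e-2j .
\end{equation}

\textbf{Step 2}: Let $([u],[v])$ be a critical point. The differential of $\varphi_\lambda(uv)$ is the composite of $\varphi_\lambda$ with the multiplication map
\[
S_{n-1}\oplus S_{n-1}\to S_{2n-2},\qquad(\dot u,\dot v)\mapsto\dot uv+u\dot v.
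\]
So $\varphi_\lambda$ kills the image of this map for some nonzero $\lambda\in\Lambda$. By Lemma~\ref{lem:pencil}, the image is $zS_{2n-2-h}$, where $z\in S_h$ defines the base divisor of $\langle u,v\rangle$. If $h\le2j$, then $z\in S_{2j}$ and the image contains $zS_{2n-2-2j}$, contrary to \eqref{eq:separate}. Hence $h>2j$. Choose a subdivisor of degree $j$ of the base divisor, with equation $z_0\in S_j$. Then
\[
uv\in W\cap z_0^2S_{2n-2-2j}.
\]

\textbf{Step 3}: The point $[z_0]$ varies in $\PP^j$. By \eqref{eq:slice}, the products $[uv]$ of critical points thus lie in a closed set of dimension at most $j+(e-2j)=e-j$. The map $([u],[v])\mapsto[uv]$ has finite fibers, so the same bound holds for $\Crit(X_\Lambda)$.
\end{proof}

\subsection{The linear term}
The divisor $\eta=0$ is not ample, so a component of $\Crit(Y_\Lambda)$ may avoid it. Such a component lies in a fiber of the second projection, and condition (A2) bounds these fibers.

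\begin{lem}\label{lem:fiber}
For every $v\in S_{n-1}$, the fiber of $Y_\Lambda$ over $[v:1]$ has dimension at most $e+1-j$.
\end{lem}

\begin{proof}
Put $v'=2t^n+v$ and $\theta=\alpha v'+\beta$. The fiber is the projectivized left kernel of the pairing $(u,\lambda)\mapsto\Res(\theta u\lambda)$ on $S_{n-1}\times\Lambda$.

We claim that on $S_{n-1}\times S_{m-1}$ this pairing has rank at least $\rho=m+j-n$. We may assume $\rho\ge1$. By \eqref{eq:size} we have $\rho\le\min(n,m)$. If the rank were less than $\rho$, Lemma~\ref{lem:hankel} would give $h\le\rho-1$ and a nonzero $z\in S_h$ such that $\Res(\theta zw)=0$ for all $w\in S_{n+m-2-h}$. Since $n+m-2-h\ge2n-j-1$, this gives
\[
\|zv'\alpha+z\beta\|<q^{-(2n-j)}.
\]
As $q$ is odd, $\deg v'=n$. So $n\le\deg(zv')<m+j$ and $\deg z<m+j-n$. This contradicts (A2) over $k$ and proves the claim.

Restricting to $\Lambda$ lowers the rank by at most $m-c$. The rank on $S_{n-1}\times\Lambda$ is therefore at least $c+j-n$, and the fiber has dimension at most $(n-1)-(c+j-n)=e+1-j$.
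\end{proof}

\begin{prop}\label{prop:critical}
We have $\dim\Crit(Y_\Lambda)\le e+1-j$.
\end{prop}

\begin{proof}
Let $\Gamma$ be an irreducible component of $\Crit(Y_\Lambda)$. Dependent differentials stay dependent on restriction to $\eta=0$, so $\Gamma\cap\{\eta=0\}\subset\Crit(X_\Lambda)$. If this intersection is nonempty, it has codimension at most one in $\Gamma$, and Proposition~\ref{prop:infinity} gives the bound. If it is empty, the image of $\Gamma$ in the second factor is a complete irreducible subvariety of an affine space. That image is a point, and Lemma~\ref{lem:fiber} gives the bound.
\end{proof}

\section{Point counts}\label{sec:count}

We use the trace formula, Poincar\'e duality, and the following standard results.
\begin{enumerate}
\item[(F1)] A variety of dimension $d$ covered by $c\geq 1$ affine open sets has no cohomology in degrees above $d+c-1$. This follows from Artin's vanishing theorem \cite[\S4.1]{BBD} and Mayer--Vietoris.
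\item[(F2)] If $Z$ is a local complete intersection of pure dimension $d$, then $\QQ_\ell[d]$ is perverse \cite[Lemma III.6.5]{KW}. In particular, for a closed subset $\Sigma\subset Z$ we have $H^i_\Sigma(Z)=0$ for $i<d-\dim\Sigma$.
\item[(F3)] For a variety $Z$ over $\FF_q$, the eigenvalues of Frobenius on $H^i_c(Z)$ have absolute value at most $q^{i/2}$ \cite[Thm.\ 3.3.1]{De}.
\item[(F4)] If $Z\subset\mathbb{A}^N$ is defined by $c$ equations of degree at most $D$, then $\sum_i\dim H^i_c(Z)\le3(D+2)^{N+c}$ \cite[Thm.\ 12]{Ka}.
\end{enumerate}

The next proposition is a version of the Hooley--Katz estimate \cite{Ho} for a product of projective spaces. We give the proof because the dependence on the dimensions matters.

\begin{prop}\label{prop:count}
Let $Z\subset\PP^r\times\PP^s$ be defined by $c\ge0$ forms of bidegree $(1,1)$ over $\FF_q$, and put $d=r+s-c$. Suppose that $2\le j\le\min(r,s,d)$ and $\dim\Crit(Z)\le d-j$. Then
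\[
\#Z(\FF_q)=\frac{q^{d+2}}{(q-1)^2}+O\bigl(rs\,4^{r+s+c}\,q^{d-(j-1)/2}\bigr),
\]
with an absolute implied constant.
\end{prop}

\begin{proof}
Write $P=\PP^r\times\PP^s$, $\Sigma=\Crit(Z)$ and $U=Z\setminus\Sigma$. Every component of $Z$ has dimension at least $d$, so it meets $U$, which is smooth of dimension $d$. Thus $Z$ is a complete intersection of pure dimension $d$.

\textbf{Step 1}: The smooth variety $P\setminus Z$ is covered by $c$ affine open sets. By (F1) and duality, $H^i_c(P\setminus Z)=0$ for $i\le d$. Hence $H^i(P)\to H^i(Z)$ is an isomorphism for $i<d$. By (F2), $H^i(Z)\to H^i(U)$ is an isomorphism for $i\le j-2$. In the same range $H_c^{2d-i}(U)\to H^{2d-i}(Z)$ is an isomorphism, because $2d-i-1>2\dim\Sigma$. Poincar\'e duality on $U$ now gives Frobenius-equivariant isomorphisms
\[
H^{2d-i}(Z)\cong H^i(P)^\vee(-d)\qquad(0\le i\le j-2).
\]
For $l\le\min(r,s)$ we have $H^{2l}(P)\cong\QQ_\ell(-l)^{l+1}$, and the odd cohomology of $P$ vanishes. These degrees therefore contribute
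\[
\sum_{0\le2l\le j-2}(l+1)q^{d-l}=\frac{q^{d+2}}{(q-1)^2}+O\bigl(j\,q^{d-(j-1)/2}\bigr)
\]
to the trace formula.

\textbf{Step 2}: The remaining cohomology lies in degrees at most $2d-j+1$. By (F3), its eigenvalues have absolute value at most $q^{d-(j-1)/2}$. The variety $P$ is a disjoint union of $(r+1)(s+1)$ affine cells. In each cell, $Z$ is defined by $c$ equations of degree at most $2$ in at most $r+s$ variables. By (F4) and excision, the sum of the Betti numbers of $Z$ is at most $3(r+1)(s+1)4^{r+s+c}$. This gives the stated error term.
\end{proof}

\section{Pair correlation}\label{sec:pairs}

\subsection{A single scale}
We can now count the pairs whose difference lies in any given ball.

\begin{thm}\label{thm:scale}
Let $q$ be odd and let $(n,m,j)$ be admissible. For every ball $B\subset\TT$ of volume $q^{-m}$,
\[
N_n(B)=q^{2n-m}\Bigl(1+O\bigl(n^2\,4^{2n+m}\,q^{-(j-1)/2}\bigr)\Bigr),
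\]
with an absolute implied constant.
\end{thm}

\begin{proof}
Put $E=n^24^{2n+m}q^{-(j-1)/2}$. Since $q$ is odd, the substitution
\[
u=x-y,\qquad v=x+y-2t^n
\]
identifies the pairs $x\ne y$ in $\mM_n$ with the pairs $(u,v)$ of polynomials over $\FF_q$ of degree less than $n$ with $u\ne0$. Under this substitution, $f(x)-f(y)=u(\alpha v+\theta_0)$. Let $\psi_{u,v}$ be the linear form on $S_{m-1}$ given by
\[
\psi_{u,v}(\lambda)=\Res\bigl(\lambda u(\alpha v+\theta_0)\bigr).
\]
Choose $\gamma\in B$ and put $\psi(\lambda)=\Res(\lambda\gamma)$. By \eqref{eq:duality}, $N_n(B)$ is the number of pairs with $\psi_{u,v}=\psi$.

For $\Lambda$ as in Section~\ref{sec:smooth}, let $A(\Lambda)$ be the number of pairs for which $\psi_{u,v}$ vanishes on $\Lambda$. By \eqref{eq:Y},
\[
A(\Lambda)=(q-1)\bigl(\#Y_\Lambda(\FF_q)-\#X_\Lambda(\FF_q)\bigr).
\]
We have $j\le n-1$, and \eqref{eq:size} gives $j\le e$. So Propositions~\ref{prop:infinity} and~\ref{prop:critical} allow us to apply Proposition~\ref{prop:count} to both varieties. The main terms combine to $q^{e+2}=q^{2n-c}$, and we obtain
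\begin{equation}\label{eq:A}
A(\Lambda)=q^{2n-\dim\Lambda}\bigl(1+O(E)\bigr).
\end{equation}

\textbf{Case 1}: Suppose $\psi=0$. Then $N_n(B)=A(S_{m-1})$, and \eqref{eq:A} is the claim.

\textbf{Case 2}: Suppose $\psi\ne0$. Then $A(\ker\psi)-A(S_{m-1})$ counts the pairs for which $\psi_{u,v}$ is a nonzero multiple of $\psi$. Scaling $u$ by $\FF_q^\times$ shows that the $q-1$ multiples occur equally often. Therefore
\[
N_n(B)=\frac{A(\ker\psi)-A(S_{m-1})}{q-1}=q^{2n-m}\bigl(1+O(E)\bigr).\qedhere
\]
\end{proof}

\subsection{Proof of the main theorem}
For the first two parts it remains to choose $j$. The third part is the function field form of an observation of Rudnick--Sarnak \cite{RS}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) The set $I$ is a finite disjoint union of balls, so we may assume that it is a ball of volume $q^{-s}$ with $s\ge0$. For large $n$, the set $B=t^{-n}I$ is a ball in $\TT$ of volume $q^{-m}$, where $m=n+s$. Put
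\[
j=\Bigl\lfloor\frac{(3-\kappa)n}{2\kappa}\Bigr\rfloor-C.
\]
We choose the integer $C$, independently of $n$, so large that
\begin{equation}\label{eq:choice}
(\kappa-1)(n+2s+2j)-\log_qc_0\le2n-2j-1.
\end{equation}
For large $n$ we have $2\le j<n$ and $s+j\le n$.

In (A1) we have $|a|\le q^{n+s+2j}$. In (A2) we have $\deg b<n\le\deg a$ and $|a|\max(1,|b|)\le q^{n+2s+2j}$. Both conditions thus follow from \eqref{eq:type} and \eqref{eq:choice}. Theorem~\ref{thm:scale} gives
\[
R_n(I)=\vol(I)+O\Bigl(n^2\bigl(64\,q^{-(3-\kappa)/(4\kappa)}\bigr)^n\Bigr).
\]
The quantity raised to the power $n$ is less than $1$ exactly when $q>2^{24\kappa/(3-\kappa)}$. If $q>2^{48}$, this inequality holds for some $\kappa>2$, which proves the assertion about Diophantine $\alpha$.

(2) Write $\vol(B)=q^{-m}$, so that $m\ge1$ and $(\kappa-1)m\le(2-\epsilon)n$. Put $j=\lfloor\epsilon n/(2\kappa)\rfloor-C$. For a suitable $C$, independent of $n$ and $B$,
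\[
(\kappa-1)(m+2j)-\log_qc_0\le2n-2j-1 .
\]
This gives (A1), and hence (A2) because $\beta=0$. So $(n,m,j)$ is admissible for large $n$. Since $m\le2n$, the relative error in Theorem~\ref{thm:scale} is
\[
O\Bigl(n^2\bigl(256\,q^{-\epsilon/(4\kappa)}\bigr)^n\Bigr).
\]
This is a power saving when $q>2^{32\kappa/\epsilon}$.

(3) Let $L\ge1$. As $\alpha$ does not have type $3$, there is a nonzero $a\in\FF_q[t]$ with $\|a\alpha\|\le q^{-3L}|a|^{-2}$. Put $n=\deg a+L$. For each $x\in\mM_n$ and each nonzero $z\in\FF_q[t]$ of degree less than $L$, the polynomial $y=x-az$ lies in $\mM_n$, and
\[
\|\alpha(x^2-y^2)\|\le\|a\alpha\|\,|z|\,|x+y|\le q^{-2n-L}\,q^{L-1}\,q^n<q^{-n}.
\]
Hence $R_n(\TT)\ge q^L-1$. Since $L$ is arbitrary and $n\ge L$, the upper limit is infinite.
\end{proof}

\end{document}
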